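\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{Pf}{\medskip\noindent{\bf Proof: }}{$\diamondsuit$\medskip}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ii}{\mathfrak i}
\newcommand{\uu}{\mathfrak u}
\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\XX}{{\bf X}}
\newcommand{\GG}{\mathcal G}
\newcommand{\YY}{\mathcal Y}

\begin{document}

\title{Embedding automorphism groups of Cartan geometries in the model group}
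\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A Cartan geometry is a curved version of a homogeneous space $G/P$. When the underlying manifold is compact, one expects the noncompact part of its automorphism group to be no more complicated than $G$. The principal tool in this direction is the embedding theorem of Bader, Frances and Melnick \cite{BFM}, a descendant of Zimmer's theorem \cite{Zi}. It has two limitations: it concerns only subgroups preserving a finite measure, and the embedding it provides is only linear.

We prove an embedding theorem that needs no invariant measure (theorem \ref{main}). For semisimple groups it gives an embedding of Lie algebras (theorem \ref{semisimple}), which answers a question of Melnick and Neusser \cite{MN2}. We also strengthen the conclusion of the original theorem under its own hypotheses (theorem \ref{refined}). We then prove the bound on nilpotence degrees conjectured in \cite{BFM} (theorem \ref{bound}) and treat the case of equality (theorem \ref{rigidity}).

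\subsection{Statement and discussion of main theorem}

{\bf Conventions and notations.} Throughout, $(M,B,\omega)$ is a smooth Cartan geometry modeled on $\XX=G/P$, with principal $P$-bundle $\pi:B\to M$ and Cartan connection $\omega$ (see \cite{Sharpe}). Both $M$ and $\XX$ are connected. The group $\Aut M$ consists of the bundle automorphisms preserving $\omega$, and $H$ is a Lie subgroup of it. Each $b\in B$ gives a linear injection
$$\iota_b:\h\to\g,\qquad \iota_b(X)=\omega_b\Big(\frac{d}{dt}\Big|_0e^{tX}b\Big).$$
For $S<H$, let $\bar S$ be the Zariski closure of $\Ad S$ in $\Aut\h$. Its \emph{discompact radical} $\bar S_d$ is the largest algebraic subgroup of $\bar S$ with no nontrivial compact algebraic quotient.

A linear group is \emph{almost algebraic} if it has finite index in its Zariski closure. A linear map $\iota:\h\to\g$ \emph{intertwines} $\check T<\Aut\g$ and $T<\Aut\h$ if $T$ preserves $\ker\iota$, the group $\check T$ preserves $\iota(\h)$, and the two groups induced on $\h/\ker\iota\cong\iota(\h)$ have the same identity component.

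The theorem of \cite{BFM} assumes that $\Ad_\g P$ is algebraic and that $S$ preserves a finite measure on $M$. It states that some $\iota_b$ intertwines an algebraic subgroup of $\Ad_\g P$ and $\bar S_d$. Our main theorem applies to the whole of $H$.

\begin{theorem}\label{main}
Suppose that $M$ is compact and $\g$ is semisimple, with $P$ arbitrary. Let $H<\Aut M$ be a Lie subgroup. Then there are
\begin{itemize}
\item an algebraic subgroup $\check H<\Aut\g$, and
\item a linear map $\iota:\h\to\g$ whose kernel is a nilpotent ideal,
\end{itemize}
such that $\iota$ intertwines $\check H$ and $\bar H_d$. For any $b\in B$, one can take $\iota$ to be a limit of conjugates of $\iota_b$.
\end{theorem}

\begin{theorem}\label{semisimple}
Suppose that $M$ is compact, and let $H<\Aut M$ be connected and semisimple with no compact factors. Assume either that $\g$ is semisimple, or that the torsion of $\omega$ vanishes at some point. Then $\h$ is isomorphic to a Lie subalgebra of $\g$.
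\end{theorem}

Melnick and Neusser, who recently extended the embedding theorem to tractor bundles, asked whether $\h$ embeds in $\g$ when a simple group $H$ acts on a closed parabolic geometry \cite[Question 1.4]{MN2}. Theorem \ref{semisimple} says that it does whenever $H$ is noncompact. For example, such a group acting conformally on a closed manifold of signature $(p,q)$, with $p+q\ge3$, embeds locally in $O(p+1,q+1)$. This was known in Lorentzian signature \cite{Pe}. Other earlier results concern groups of maximal real rank \cite{BN,FZ,BFM}, groups of rank one \cite{Pe}, and $SU(p',q')$ \cite{MN2}.

None of the hypotheses of theorem \ref{semisimple} can be dropped. The compact group $F_4$ acts conformally on the Cayley plane, but $\mathfrak f_4$ does not embed in $\mathfrak{so}(17,1)$. A left-invariant metric on $SL(3,\RR)$ shows that $M$ must be compact. Section \ref{example} gives an action of $SL(2,\RR)$ on a compact geometry with torsion and with $\g$ solvable.

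The action of $G$ on a flag manifold shows that $\check H$ cannot be taken inside $\Ad_\g P$. We do not know whether $\iota$ can always be taken injective in theorem \ref{main}. Like \cite{BFM}, we obtain nothing for discrete $H$.

\subsection{Subgroups preserving a measure}

We call the geometry \emph{parabolic} if $\p$ is a parabolic subalgebra and $G$ is semisimple, with finite center, finitely many components and no compact factors. We never assume that $\omega$ is regular or normal. The nilradical of a parabolic subalgebra $\dd$ is written $\dd_+$.

\begin{theorem}\label{refined}
Suppose that $\Ad_\g P$ is almost algebraic and that $S<H$ preserves a finite measure on $M$. For almost every $x$ and every $b\in\pi^{-1}(x)$, the map $\iota_b$ intertwines an almost algebraic subgroup $\check S<\Ad_\g P$ and $\bar S_d$. Moreover, there is an $\check S$-invariant subalgebra $\dd$, with $\p\subset\dd\subset\g$, such that:
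\begin{enumerate}
\item $\iota_b[X,Y]=[\iota_bX,\iota_bY]$ whenever $\iota_bX\in\dd$.
\item If $(e,\eta,f)$ is an $\mathfrak{sl}_2$-triple with $e,\eta\in\p$ and $\ad e\in\check{\mathfrak s}$, then $f\in\dd$.
\item If the geometry is parabolic, then $\check S\cap\exp(\ad\dd_+)$ is trivial.
\end{enumerate}
\end{theorem}

The first assertion is the theorem of \cite{BFM}, and (1)--(3) are the improvement. For $P$ a maximal parabolic subgroup they give a dichotomy: either $\iota_b$ is an embedding of Lie algebras, or $\check S$ embeds in the reductive Levi quotient of $\Ad_\g P$.

\subsection{Bounds on automorphism groups}

Let $n(R)$ be the largest nilpotence degree of a connected nilpotent subgroup of the Lie group $R$. For compact geometries, \cite{BFM} proves $n(H)\le n(P)+1$, and conjectures that the $1$ can be removed in the parabolic case.

\begin{theorem}\label{bound}
If $(M,B,\omega)$ is a compact parabolic geometry, then $n(H)\le n(P)$ for every Lie subgroup $H<\Aut M$.
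\end{theorem}

\subsection{A rigidity result for parabolic geometries}

The bound is attained on the model. Up to coverings, this is the only case.

\begin{theorem}\label{rigidity}
Let $(M,B,\omega)$ be a compact parabolic geometry with $\g$ simple. If $n(H)=n(P)\ge2$ for some Lie subgroup $H<\Aut M$, then the geometry is flat and complete. Hence $M\cong\Gamma\backslash\widetilde\XX$ for a discrete group $\Gamma$ of automorphisms of the universal cover $\widetilde\XX$.
\end{theorem}

Frances and Melnick proved theorems \ref{bound} and \ref{rigidity} for conformal structures \cite{FM}. Both hypotheses of theorem \ref{rigidity} are needed. A curved conformal Riemannian manifold with a circle action has $n(H)=n(P)=1$. For $\g$ not simple, one can take the product of a model with a curved geometry.

\section{Automorphisms of a Cartan geometry}

\subsection{The curvature map}

Read through $\omega$, the curvature $K=d\omega+\frac12[\omega,\omega]$ is a map $\kappa:B\to\Lambda^2\g^*\otimes\g$. It is $H$-invariant and $P$-equivariant, and $\kappa_b(v,\cdot)=0$ for $v\in\p$. The torsion vanishes at $\pi(b)$ when $\kappa_b$ takes values in $\p$. We also have $\iota_{hbp^{-1}}=\Ad p\circ\iota_b\circ\Ad h^{-1}$.

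Since $\omega$ is $H$-invariant, Cartan's formula gives, along any curve $\beta$ in $B$,
\begin{equation}\label{transport}
\frac d{dt}\,\iota_\beta X=[\iota_\beta X,\omega(\beta')]-\kappa_\beta(\iota_\beta X,\omega(\beta')).
\end{equation}
Taking $\beta(t)=e^{tY}b$ recovers the formula of \cite[\S2.1]{BFM}, where the bracket of $\h$ has the opposite sign:
\begin{equation}\label{bracket}
\iota_b[X,Y]=[\iota_bX,\iota_bY]-\kappa_b(\iota_bX,\iota_bY).
\end{equation}

\subsection{The kernel of the curvature}

For $v\in\g$ let $\tilde v=\omega^{-1}(v)$. If $v\in\p$, then $[\tilde v,\tilde w]=\widetilde{[v,w]}$ for all $w\in\g$, and $\tilde v$ acts as $-v$ on $P$-equivariant functions. The derivatives
$$D^k\kappa(u_1,\dots,u_k)=\tilde u_1\cdots\tilde u_k\kappa$$
are $H$-invariant and $P$-equivariant, and take values in tensor spaces over $\g$. Define
\begin{align*}
\dd_b&=\{v\in\g\ |\ D^k\kappa_b(u_1,\dots,u_k)(v,\cdot)=0\text{ for all }k\text{ and all }u_i\},\\
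\ii_b&=\{e\in\p\ |\ e.D^k\kappa_b=0\text{ for all }k\}.
\end{align*}
Thus $\dd_b=\g$ exactly when $\kappa$ vanishes to infinite order at $b$.

\begin{lemma}\label{subalgebra}
The space $\dd_b$ is a subalgebra containing $\p$.
\end{lemma}

\begin{Pf}
Write $\equiv$ for equality to infinite order at $b$, so that $v\in\dd_b$ means $i_{\tilde v}K\equiv0$. Let $v,w\in\dd_b$. The Bianchi identity $dK=[K,\omega]$ gives $L_{\tilde v}K\equiv[K,v]$. Hence
$$i_{[\tilde v,\tilde w]}K=L_{\tilde v}i_{\tilde w}K-i_{\tilde w}L_{\tilde v}K\equiv0.$$
Finally, $\omega([\tilde v,\tilde w])=[v,w]-\kappa(v,w)\equiv[v,w]$.
\end{Pf}

The next proposition is a formal analogue of the vanishing of curvature along rational curves in holomorphic Cartan geometries \cite{BM}. Related vanishing theorems for Killing fields of normal parabolic geometries appear in \cite{MN1,KT}.

\begin{proposition}\label{sl2}
Let $\g=\bigoplus_{j\in{\bf Z}}\g_j$ be a Lie algebra grading, possibly trivial, with $\g_j\subset\p$ for $j>0$. Let $(e,\eta,f)$ be an $\mathfrak{sl}_2$-triple with $e\in\g_s\cap\p$, $\eta\in\g_0\cap\p$ and $f\in\g_{-s}$, where $s\ge0$. If $e+e'\in\ii_b$ for some $e'\in\bigoplus_{j>s}\g_j$, then $f\in\dd_b$.
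\end{proposition}

\begin{Pf}
Give the tensor spaces the induced gradings, and let $-C$ be the lowest degree in $\Lambda^2\g^*\otimes\g$. For homogeneous $u_i$, we claim that $(\tilde u_1\cdots\tilde u_k\kappa)(b)$ lies in degrees at least $-C+\sum\deg u_i$. This is clear if no $u_i$ has positive degree. Otherwise commute such a $\tilde u_i$ to the right end, where it acts as $-u_i$, and use induction on $k$. So the degrees occurring in $D^k\kappa_b$ are bounded below independently of $k$.

Let $\psi^k$ be obtained from $D^k\kappa$ by inserting $f$ as the first argument of $\kappa$. Suppose $f\notin\dd_b$. Let $r$ be the least degree occurring in any $\psi^k(b)$, and let $\psi$ be a $\psi^k$ in which it occurs. Since $[e,f]\in\p$ and $[\eta,f]=-2f$, equivariance gives
$$\tilde e\psi=-e.\psi,\qquad\tilde\eta\psi=-(\eta+2).\psi.$$
The fields $\tilde e,\tilde\eta,\tilde f$ satisfy the $\mathfrak{sl}_2$ relations, so $\tilde e\tilde f^m=\tilde f^m\tilde e+m\tilde f^{m-1}(\tilde\eta-m+1)$. Put $\psi_m=(\tilde f^m\psi)(b)$. The hypothesis $e+e'\in\ii_b$ yields
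$$0=(\tilde e'\tilde f^m\psi)(b)-e.\psi_m-m(\eta+m+1).\psi_{m-1}.$$
The first term lies in degrees greater than $r+s-ms$, and $\psi_m$ lies in degrees at least $r-ms$. The components $x_m$ of $\psi_m$ of degree $r-ms$ therefore satisfy
$$x_0\ne0,\qquad e.x_0=0,\qquad e.x_m=-m(\eta+m+1).x_{m-1}.$$

Let $y_0\neq0$ be the component of $x_0$ of some $\eta$-weight $\lambda$. It is a highest weight vector, so $\lambda$ is a nonnegative integer. Let $y_m$ be the component of $x_m$ of weight $\lambda-2m$. Then
$$e.y_m=-m(\lambda+3-m)\,y_{m-1},$$
so $e^{\lambda+1}.y_{\lambda+1}$ is a nonzero multiple of $y_0$. Hence $y_{\lambda+1}\neq0$ and $e^{\lambda+2}.y_{\lambda+1}=0$. This is impossible, because $e^{\lambda+2}$ is injective on the weight space $-\lambda-2$ of any finite-dimensional $\mathfrak{sl}_2$-module.
\end{Pf}

\section{Background on algebraic groups}

\subsection{Invariant vectors, measures and orbits}

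\begin{lemma}\label{bounded}
Let $M$ be compact. A continuous $H$-equivariant map from $M$ to an algebraic representation of $\bar H$ takes values in the $\bar H_d$-fixed vectors.
\end{lemma}

\begin{Pf}
The $H$-orbit of any value is bounded, so $H$ acts on its span through a relatively compact group. Compact linear groups are real algebraic. Hence $\bar H$ acts on this span through a compact group, and $\bar H_d$ acts trivially.
\end{Pf}

\begin{theorem}[{Borel density; \cite[3.11]{Shalom}, \cite[3.1]{BFM}}]\label{borel}
A finite $S$-invariant measure on a real algebraic $\bar S$-variety is supported on the $\bar S_d$-fixed points.
\end{theorem}

\begin{theorem}[\cite{Bi,RS}]\label{git}
Let a real reductive algebraic group $\GG$ act linearly on $U$. The closure of every $\GG$-orbit contains a closed $\GG$-orbit. If $\GG u$ is closed, then so is $\GG_\CC u\subset U_\CC$. Distinct closed $\GG_\CC$-orbits are separated by $\GG_\CC$-invariant polynomials.
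\end{theorem}

\subsection{Restricted roots and nilpotent subalgebras}

Let $\p$ be parabolic. Fix a minimal parabolic subalgebra $\p_0=\mathfrak m+\mathfrak a+\n\subset\p$, with restricted root spaces $\g_\alpha$ and opposite nilradical $\n^-$ (see \cite{Kn}). Let $\n^k$ be the sum of the root spaces of height at least $k$, and let $d$ be the maximal height. The simple root spaces generate $\n$, which therefore has degree $d$. If $\g$ is simple, then $\n^d=\g_\theta$ for the highest root $\theta$, and every simple root occurs in $\theta$.

Call $E\in\n$ \emph{regular} if its component in each simple root space is nonzero. The lower central series of a Lie algebra $\uu$ is written $\uu_1=\uu$, $\uu_{k+1}=[\uu,\uu_k]$. We use the following standard facts.

\begin{itemize}
\item[(R1)] A nonzero $e\in\g_\alpha$ lies in a triple $(e,\alpha^\vee,f)$ with $f\in\g_{-\alpha}$. Thus $\ad e$ is injective on $\g_\beta$ when $\beta(\alpha^\vee)<0$.
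\item[(R2)] A regular $E$ lies in no minimal parabolic subalgebra other than $\p_0$, so its centralizer lies in $\p_0$. This follows from the Bruhat decomposition, since $\n\cap w\p_0$ omits a simple root space for every Weyl element $w\ne1$.
\item[(R3)] A subalgebra of $\p$ consisting of nilpotent elements is conjugate into $\n$ under $P$. The same holds with $\g$ and $G$ in place of $\p$ and $P$.
\item[(R4)] If $\g$ is simple and $\uu\subset\n$ has degree $d$, then the regular elements of $\uu$ are Zariski open and dense. Indeed, a $d$-fold bracket depends only on the components of height one.
\item[(R5)] Let $\mathfrak v\subset\g$ be a nilpotent subalgebra, and let $Z=Z_s+Z_n$ denote Jordan decomposition. For $Z\in\mathfrak v$, the element $Z_s$ centralizes $\mathfrak v$. The map $Z\mapsto Z_n$ is a homomorphism on $\mathfrak v$, and is the identity on $[\mathfrak v,\mathfrak v]$.
\end{itemize}
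By (R3) and (R5), $n(P)=d$.

\section{Proofs of the embedding theorems}

\subsection{Proof of the main theorem \ref{main}}

The groups $\GG=\Aut\g$ and $\bar H$ have commuting actions on
$$U=\Hom(\h,\g)\times(\Lambda^2\g^*\otimes\g).$$
The map $b\mapsto u_b=(\iota_b,\kappa_b)$ is $H\times P$-equivariant. Let $I_k$ be the finite-dimensional $\bar H$-module of $\GG_\CC$-invariant polynomials of degree at most $k$ on $U_\CC$. Since $\Ad_\g P<\GG$, evaluation at $u_b$ defines a continuous $H$-equivariant map $M\to I_k^*$. By lemma \ref{bounded},
$$q(\sigma u_b)=q(u_b)\qquad\text{for every invariant polynomial }q\text{ and every }\sigma\in\bar H_d.$$

Fix $b$, and choose $u=(\iota,\kappa')$ in a closed $\GG$-orbit contained in the closure of $\GG u_b$. For $\sigma\in\bar H_d$, invariant polynomials take the same values at $u$, $u_b$, $\sigma u_b$ and $\sigma u$. The $\GG_\CC$-orbits of $u$ and $\sigma u$ are closed, so they coincide by theorem \ref{git}. Differentiating and taking real parts shows that the tangent space to $\bar H_du$ at $u$ lies in $\g.u$.

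Consequently the stabilizer $R$ of $u$ in $\GG\times\bar H_d$ projects onto an open subgroup of $\bar H_d$. Every $(\gamma,\sigma)\in R$ satisfies $\gamma\circ\iota=\iota\circ\sigma$. Hence $\iota$ intertwines $\bar H_d$ and the Zariski closure $\check H$ of the projection of $R$ to $\GG$.

It remains to control $\ker\iota$, and this is why $\kappa$ was included in $u_b$. For $X\in\h$, consider the endomorphism
$$A_X(u)=\ad(\iota X)-\kappa'(\iota X,\cdot)$$
of $\g$, which depends polynomially and $\GG$-equivariantly on $u$. (At $u_b$ this is the expression in \v Cap's connection for Killing fields \cite{Ca}.) Equation \eqref{bracket} says that
$$A_X(u_b)\circ\iota_b=\iota_b\circ\ad X.$$
This condition is closed and $\GG$-invariant, so it holds at $u$ as well. Therefore $\ker\iota$ is an ideal.

If $\iota X=0$, then $A_X(u)=0$. The characteristic polynomial of $A_X$ is $\GG$-invariant, so $A_X(u_b)$ is nilpotent. Since $\iota_b$ is injective, $\ad X$ is nilpotent. By Engel's theorem, $\ker\iota$ is nilpotent. $\diamondsuit$

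\subsection{Semisimple groups: proof of \ref{semisimple}}

Here $\bar H_d$ has Lie algebra $\ad\h\cong\h$.

Suppose first that $\g$ is semisimple. The map $\iota$ above is injective, because $\h$ has no nonzero nilpotent ideal. The Lie algebra $\mathfrak r\subset\g\oplus\h$ of $R$ projects onto $\h$, so by Levi's theorem it contains a copy of $\h$. It also projects injectively to $\g$: if $(0,X)\in\mathfrak r$, then $\iota\circ\ad X=0$, so $X=0$. Thus $\h$ embeds in $\g$.

Now let $\g$ be arbitrary, and suppose that $\kappa_b$ takes values in $\p$. Let $\mathcal A$ be the unital associative algebra generated by $\ad\iota_b(\h)$, and let $\mathcal J$ be its radical. Define a linear form on the tensor algebra of $\h$ by
$$t(X_1\otimes\dots\otimes X_k)=\operatorname{tr}(\ad\iota_bX_1\cdots\ad\iota_bX_k).$$
It depends only on $\pi(b)$, so it is $H$-invariant by lemma \ref{bounded}. The kernel of the map from the tensor algebra onto $\mathcal A/\mathcal J$ is $\{a\ |\ t(aa')=0\text{ for all }a'\}$. Hence $H$ acts by automorphisms on $\mathcal A/\mathcal J$, and the natural map $j:\h\to\mathcal A/\mathcal J$ is equivariant.

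We show that the ideal $\mathfrak k=\ker j$ is zero. The subalgebra $\uu\subset\g$ generated by $\iota_b(\mathfrak k)$ is nilpotent, since $\ad\uu\subset\mathcal J$. Suppose $\iota_b(\mathfrak k)\subset\uu_k+\p$, which holds for $k=1$. Then in fact $\iota_b(\mathfrak k)\subset\uu_k+(\p\cap\uu)$, so brackets of elements of $\iota_b(\mathfrak k)$ lie in $\uu_{k+1}+\p$. Since $\mathfrak k=[\mathfrak k,\mathfrak k]$, equation \eqref{bracket} gives $\iota_b(\mathfrak k)\subset\uu_{k+1}+\p$. By induction $\iota_b(\mathfrak k)\subset\p$. Now \eqref{bracket} shows that $\iota_b$ embeds the semisimple algebra $\mathfrak k$ in $\uu$, so $\mathfrak k=0$.

The Lie algebra $\mathfrak l$ generated by $j(\h)$ generates the semisimple algebra $\mathcal A/\mathcal J$, so it is reductive. Its center lies in the center of $\mathcal A/\mathcal J$, on which the connected group $H$ acts trivially. As $j$ is injective, $\h$ acts faithfully by derivations on $[\mathfrak l,\mathfrak l]$, and so embeds in it. Finally, $\mathfrak l$ is a quotient of a subalgebra of $\g$, and Levi's theorem lifts the embedding to $\g$. $\diamondsuit$

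\subsection{An example with torsion}\label{example}

Let $H=SL(2,\RR)$, and let $P\cong\RR\ltimes\RR$ be the identity component of a Borel subgroup. Embed $P$ in $L=\mathrm{Sol}=P\ltimes\RR$, and let $\Gamma<L$ be a cocompact lattice. The group $P$ acts on $B=H\times L/\Gamma$ by $(h,y)p=(hp,p^{-1}y)$, with compact quotient.

The left-invariant fields on $H$ and the action of $L$ frame $B$ by the $P$-module $\h\oplus\mathfrak l$. This module is the direct sum of the diagonal copy of $\p$ and $\h\oplus\RR\cong\RR^4$. The framing is thus an $H$-invariant Cartan connection modeled on $(P\ltimes\RR^4)/P$. Here $\g$ is solvable, so it does not contain $\h$.

\subsection{Proof of theorem \ref{refined}}

We first construct $\check S$ so that it fixes every $D^k\kappa_b$. This step is known (see \cite[Theorem 5.3]{Me} and \cite[\S3]{MN2}), and we recall the argument.

Replace $S$ by a countable subgroup with the same Zariski closure. Fix $k$, and consider the equivariant map $b\mapsto(\iota_b,\kappa_b,\dots,D^k\kappa_b)$. The orbits of $\bar S\times\Ad_\g P$ on its target are locally closed, so the orbit space is countably separated. Disintegrate the measure over this space. Almost every conditional measure is $S$-invariant and is carried by the preimage of a single orbit $O$.

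We have $O/\Ad_\g P\cong\bar S/T$ with $T$ almost algebraic. By theorem \ref{borel}, $\bar S_d$ lies in a conjugate of the Zariski closure of $T$. Since $\bar S_d$ is normal, its identity component acts trivially on $\bar S/T$.

So for almost every $x$, every $b$ above it and every $k$, the map $\iota_b$ intertwines $\bar S_d$ and
$$\check S_k=\{p\in\Ad_\g P\ |\ p\text{ fixes }\kappa_b,\dots,D^k\kappa_b,\text{ and }p\circ\iota_b\in\iota_b\circ\bar S_d\}.$$
These groups are the intersections of $\Ad_\g P$ with a decreasing sequence of algebraic groups. They therefore stabilize, at a group $\check S$.

Take $\dd=\dd_b$, which is $\check S$-invariant. Assertion (1) follows from \eqref{bracket}. If $e\in\p$ and $\ad e\in\check{\mathfrak s}$, then $e\in\ii_b$, so (2) is proposition \ref{sl2} for the trivial grading. An almost algebraic group contains the one-parameter group through each of its unipotent elements. Hence (3) follows from part (a) of the corollary below. $\diamondsuit$

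\begin{corollary}\label{roots}
For a parabolic geometry and any $b\in B$:
\begin{itemize}
\item[(a)] $\ii_b\cap(\dd_b)_+=0$.
\item[(b)] If an element of $\ii_b\cap\n$ has a nonzero component in a simple root space $\g_\beta$, then $\g_{-\beta}\subset\dd_b$.
\end{itemize}
\end{corollary}

\begin{Pf}
By lemma \ref{subalgebra}, $\dd_b$ is a standard parabolic subalgebra. Grade $\g$ by assigning positive integer degrees to the simple roots. Suppose that the lowest homogeneous component of an element of $\ii_b\cap\n$ lies in a single root space $\g_\alpha$. By (R1) and proposition \ref{sl2}, $\dd_b$ meets $\g_{-\alpha}$, and therefore contains it.

For (a), choose the degrees to separate the roots, and note that $\g_{-\alpha}\not\subset\dd_b$ when $\g_\alpha\subset(\dd_b)_+$. For (b), give $\beta$ degree $1$ and the other simple roots degree $2$.
\end{Pf}

\section{Proof of the bound on automorphism groups}

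From now on the geometry is compact and parabolic, and we may assume that $H$ is connected and nilpotent.

\begin{lemma}\label{uni}
There are $b\in B$, a subalgebra $\uu\subset\n\cap\ii_b$, and a surjective homomorphism $\rho:\uu\to\ad\h$ such that $[Z,\iota_bY]=\iota_b(\rho(Z)Y)$ for all $Z\in\uu$ and $Y\in\h$.
\end{lemma}

\begin{Pf}
The group $H$ is amenable, so it preserves a probability measure, and $\bar H_d=\Ad H$ is unipotent. Take $\check S$ as constructed above for $S=H$. A reductive Levi factor of $\check S$ has finite image in $\Ad H$, so the unipotent radical maps onto $\Ad H$. Let $\uu\subset\p$ be its Lie algebra. By (R3), we can move $b$ in its fiber so that $\uu\subset\n$.
\end{Pf}

Write $\iota=\iota_b$. For $X\in\h$, let $\check X$ denote any element of $\uu$ with $\rho(\check X)=\ad X$. The key identity is
\begin{equation}\label{commute}
[\check X,\iota X]=\iota[X,X]=0.
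\end{equation}
Note also that, as $\check X$ ranges over a Zariski dense subset of $\uu$, the corresponding $X$ span $\h$.

\medskip\noindent{\bf Proof of theorem \ref{bound}: }
Suppose $\h_{d+1}\ne0$. Since $\uu_{d+1}=0$, the ideal $\h_{d+1}$ is central. There are $Z\in\uu_d$ and $Y\in\h$ with $W=\rho(Z)Y\neq0$, and $W\in\h_{d+1}$.

Consider a simple factor of $\g$ in which $Z$ has a nonzero component. The projection of $\uu$ to this factor has degree $d$, so by (R4) the projection of a generic $\check X$ is regular. By \eqref{commute} and (R2), the projection of $\iota(\h)$ to this factor lies in $\p_0$.

It follows that $\ad\iota Y$ preserves the sum of the highest root spaces of these factors. It acts on this sum through $\mathfrak m+\mathfrak a$, hence semisimply. This sum contains $Z$, and therefore contains $\iota W=[Z,\iota Y]$. In particular $\iota W\in\p$, so \eqref{bracket} gives $[\iota Y,\iota W]=\iota[Y,W]=0$. Thus $(\ad\iota Y)^2Z=0$ while $(\ad\iota Y)Z\neq0$, which contradicts semisimplicity. $\diamondsuit$

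\section{A rigidity result for parabolic geometries}

We now prove theorem \ref{rigidity}, so $\g$ is simple and $\h$ is nilpotent of degree $d\ge2$. Let $F\subset B$ be the set where $\kappa$ vanishes to infinite order. It is closed and $H\times P$-invariant. We show that $F$ is nonempty, and then that the geometry can be developed indefinitely without leaving $F$.

\subsection{A point where the curvature vanishes to infinite order}

\begin{proposition}\label{flatpoint}
The point $b$ of lemma \ref{uni} lies in $F$.
\end{proposition}

\begin{Pf}
Suppose $\dd_b\ne\g$. Then $\g_\theta\subset(\dd_b)_+$, so $\uu\cap\g_\theta=0$ by corollary \ref{roots}(a). As $\uu_{d-1}\neq0$, some $(d-1)$-fold bracket in $\uu$ has a nonzero component in a root space $\g_{\theta-\alpha}$, with $\alpha$ simple. Hence $\uu$ projects nontrivially to $\g_\beta$ for each simple root $\beta$ occurring in $\theta-\alpha$.

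By corollary \ref{roots}(b), $\uu$ cannot project nontrivially to every simple root space. So it projects trivially to $\g_\alpha$, and $\alpha$ has coefficient $1$ in $\theta$. The list of highest roots shows that $\theta-\alpha$ is then a root only in type $A_d$, with $\alpha$ an end node. Number the simple roots $\alpha_1,\dots,\alpha_d=\alpha$.

Grade $\g=\bigoplus_{|j|\le d-1}\g[j]$ by giving $\alpha$ degree $0$ and the other simple roots degree $1$. Then $\uu\subset\g[\ge1]$.

We claim that $\iota(\h)\subset\g[\ge0]$. The height one part of a generic $\check X$ is $E_1=\sum_{i<d}e_i$, with $0\neq e_i\in\g_{\alpha_i}$. By \eqref{commute}, $E_1$ commutes with the component of $\iota X$ of lowest height. Now $E_1$ is regular in the Levi subalgebra with simple roots $\alpha_1,\dots,\alpha_{d-1}$, so by (R2) it commutes with no nonzero element of negative height there. The remaining negative root spaces are the $\g_{-(\alpha_i+\dots+\alpha_d)}$. By (R1), $\ad E_1$ maps the $i$th injectively to the next when $i<d$. So the lowest component of $\iota X$ has nonnegative height or lies in $\g_{-\alpha}$, and the claim follows.

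Let $\bar X\in\g[0]$ and $\hat X\in\g[1]$ be the components of $\iota X$ and $\check X$. Given $X,Y\in\h$, the component of $\iota[X,Y]$ in $\g[1]$ is
$$w=[\bar X,\hat Y]=-[\bar Y,\hat X],$$
and \eqref{commute} gives $[\bar X,\hat X]=0$. Since $\iota[X,Y]\in\g[\ge1]\subset\p$, equation \eqref{bracket} gives, for all $T\in\h$,
$$[\iota T,\iota[X,Y]]=\iota[T,[X,Y]]=[\check T,\iota[X,Y]]\in\g[\ge2].$$
Hence $[\bar T,w]=0$. So $\hat X$ and $\hat Y$ lie in the generalized kernel of $\ad\bar X$, and $\hat X$ lies in that of $\ad\bar Y$. The nilpotent parts $x,y$ of $\bar X,\bar Y$ therefore satisfy
$$[x,\hat X]=0,\qquad[x,\hat Y]=w=-[y,\hat X].$$

Suppose $w\neq0$, so that $x,y\neq0$. The algebra $\g[0]$ has semisimple real rank one. By its Bruhat decomposition, $(x,y)$ is conjugate into $\g_\alpha\times\g_\alpha$ or into $\g_\alpha\times\g_{-\alpha}$. The eigenvalues of $\alpha^\vee$ on $\g[1]$ lie in $\{-1,0,1\}$. By (R1), $\ad x$ and $\ad y$ have the same kernel on $\g[1]$ in the first case, and their images meet trivially in the second. Either way $w=0$.

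Thus $\iota(\h_2)\subset\g[\ge2]$. Applying $\uu$ repeatedly gives $\iota(\h_d)\subset\g[\ge d]=0$, a contradiction.
\end{Pf}

\subsection{Horizontal lifts}

Fix any $b_0\in F$. Let $P_0<P$ be the connected subgroup with Lie algebra $\p_0$. Let $B'$ be the component of $B$ containing $b_0$. Then $M_0=B'/P_0$ is a compact Cartan geometry on which $H$ acts. Choose a reduction $B_c\subset B'$ to a compact subgroup of $P_0$.

Let $\GG$ now denote the group of inner automorphisms of $\g$, with Iwasawa subgroups $N$ and $A$. Let $\XX_0$ be the variety of minimal parabolic subalgebras, with base point $o=\p_0$. Put
$$\mathcal E=(B'\times\GG)/P_0,\qquad\pr:\mathcal E\to\XX_0,\quad\pr[b,g]=g.o.$$
A curve in $\mathcal E$ is \emph{horizontal} if it has the form $[\beta,g]$ with $\omega(\beta')=g^{-1}g'$. These curves are tangent to a distribution that $\pr$ maps isomorphically to $T\XX_0$. So horizontal lifts of Lipschitz paths exist locally and are unique. The group $H\times\GG$ acts on $\mathcal E$ preserving horizontality. The functions $J^k[b,g]=g.D^k\kappa_b$ are $H$-invariant and $\GG$-equivariant.

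By \eqref{bracket}, $\iota_{b_0}$ is a homomorphism. By (R2)--(R5), it has a conjugate $\iota_0=g_0\circ\iota_{b_0}$ with image in $\p_0$, such that the nilpotent part of $\iota_0X$ is regular for generic $X$. Fix such an $X$ which also satisfies $[X,\h_{d-1}]\ne0$. Write $\iota_0X=c+E$, with $c$ semisimple and $E$ regular, and let $E_1$ be the height one part of $E$.

The image of $c$ in $\mathfrak m+\mathfrak a$ commutes with $E_1$, so its $\mathfrak a$-part is zero. Hence $\{e^{tc}\}$ is relatively compact. Define
$$\YY=\{[b,g]\in\mathcal E\ |\ b\in F,\ g\circ\iota_b=\iota_0\}.$$
By \eqref{transport}, a horizontal curve that meets $\YY$ and lies over $F$ stays in $\YY$. The flow $\Phi^t=(e^{tX},e^{t(c+E)})$ preserves $\YY$, and its orbits in $\YY$ are horizontal.

We say that a path in $\XX_0$ \emph{lifts} if it has a horizontal lift contained in $\YY$ through every point of $\YY$ above any of its points. For $t>0$, let $\delta_t\in A$ act as $t^j$ on the root spaces of height $j$.

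\begin{lemma}\label{frames}
For $z\in\YY$, one can write $\Phi^tz=[b_t,n_tm_t]$ with $b_t\in B_c$, $m_t$ bounded in $\GG$, $n_t\in N$, and $\delta_t^{-1}n_t\delta_t\to1$ as $t\to\infty$.
\end{lemma}

\begin{Pf}
Let $x\in M_0$ be the projection of $z$. Use a principal connection on $B_c$ to lift the orbit $e^{tX}x$ to a curve $b_t$. Write $\Phi^tz=[b_t,g_t]$, and take the Iwasawa decomposition $g_t=n_ta_tk_t$.

\emph{The element $a_t$ is bounded.} The maps $\iota_{b_t}=g_t^{-1}\iota_0$ stay in a compact set of injections. The nilpotent part $g_t^{-1}E$ of $\iota_{b_t}X$ is bounded, since $\ad(g_t^{-1}E)$ is a fixed polynomial in $\ad\iota_{b_t}X$. As $E$ is regular, $\beta(\log a_t)$ is bounded below for each simple root $\beta$. Since $0\ne\iota_0(\h_d)\subset\g_\theta$, uniform injectivity bounds $\theta(\log a_t)$ above. So $m_t=a_tk_t$ is bounded.

\emph{Invariant measures on the orbit closure are carried by zeros of $X$.} Take an $e^{tX}$-invariant probability measure on the closure of the forward orbit of $x$. Apply theorem \ref{refined} on $M_0$ with $S=\{e^{tX}\}$. Above almost every point there is a limit $b$ of some sequence $b_{t_k}$. Passing to a subsequence, $m_{t_k}\to m$ and
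$$\iota':=m\circ\iota_b=\lim n_{t_k}^{-1}\iota_0.$$
This is an embedding of $\h$ in $\p_0$, and the nilpotent part of $\iota'X$ lies in $E+\n^2$. The theorem, with Jordan decomposition in $\check{\mathfrak s}$, gives a nilpotent element $\check X\in m.\p_0$ such that
$$[\check X,\iota'Z]=\iota'[X,Z]\qquad\text{for all }Z\in\h.$$

In particular $\check X$ commutes with $\iota'X$, hence with its nilpotent part. So $\check X\in\n$ by (R2), and its height one part $\check X_1$ commutes with $E_1$. For adjacent simple roots $\beta,\gamma$ this gives $[\check X_\beta,E_\gamma]+[\check X_\gamma,E_\beta]=0$. By (R1) and connectedness of the Dynkin diagram, $\check X_1$ is zero or regular.

Choose $Z\in\h_{d-1}$ with $[X,Z]\ne0$. The semisimple part of $\iota'Z$ commutes with $\iota'X-\check X$, because $\iota'Z$ does. It commutes with $\iota'X$ by (R5), hence with $\check X$. Thus
$$0\neq\iota'[X,Z]=[\check X,(\iota'Z)_n],\qquad(\iota'Z)_n\in\n^{d-1},$$
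which forces $\check X_1\ne0$. So $\check X$ is regular, and $m.\p_0=\p_0$ by (R2). Hence $\iota_bX\in\p_0$, which means that the vector field $X$ vanishes at the projection of $b$ to $M_0$.

\emph{Conclusion.} Every limit of the time averages along the orbit of $x$ is such a measure. So the orbit segment of duration $t$ has length $o(t)$ in $M_0$. We have $g_t^{-1}g_t'=\omega(b_t')$, and $m_t$ is bounded. Therefore the curve $n_t$ has length $o(t)$ in a left-invariant metric on $N$. Conjugation by $\delta_t^{-1}$ multiplies lengths in $N$ by $O(1/t)$, so $\delta_t^{-1}n_t\delta_t\to1$.
\end{Pf}

\subsection{Lifting orbits}

The next proof contracts a path by automorphisms in order to develop it, a technique also used in \cite{FM,Er}.

\begin{lemma}\label{arcs}
For $y\in\XX_0$, the arc $\gamma_y(u)=e^{uE}y$, $u\in[0,\infty]$, ends at $o$. In the parameter $1/u$ it is smooth at $o$, jointly with $y$ in a given Bruhat cell. The arc $\gamma_y$ lifts, and so does the corresponding arc for $-E$.
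\end{lemma}

\begin{Pf}
Write $y=n'w$, with $n'\in N$ and $w$ the $A$-fixed point of the Bruhat cell. As $u\to\infty$, the rational curve $\delta_ue^{E_1}w=e^{uE_1}w$ converges to a fixed point of $e^{\RR E_1}$. This point is $o$, by (R2). So $e^{E_1}w$ lies in the basin of $o$ for $\delta_u$, which is the open cell $\exp(\n^-).o\cong\n^-$.

For $n\in N$ we have
\begin{equation}\label{rescale}
n^{-1}e^{uE}n'w=\delta_u\,(\delta_u^{-1}n^{-1}\delta_u)(\delta_u^{-1}e^{uE}\delta_u)(\delta_u^{-1}n'\delta_u)\,w.
\end{equation}
The three factors in parentheses are polynomial in $1/u$, with limits $1$, $e^{E_1}$ and $1$. On $\n^-$, the element $\delta_u$ acts by positive powers of $1/u$. Taking $n=1$ proves the first two assertions.

Let $z\in\YY$ lie above a point of $\gamma_y$, and use the notation of lemma \ref{frames}, with $g_\tau=n_\tau m_\tau$. Write $e^{\tau c}y=n'_\tau w$, with $n'_\tau\in N$ bounded. The path $g_\tau^{-1}e^{\tau(c+E)}\gamma_y$ passes through $o$. Up to the bounded factor $m_\tau^{-1}$, it is the path \eqref{rescale} with $n=n_\tau$, $n'=n'_\tau$ and $u\in[\tau,\infty]$.

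Use the parameter $\lambda=\tau/u\in[0,1]$. By lemma \ref{frames}, the three factors converge in $C^1[0,1]$ to $1$, $e^{E_1}$ and $1$ as $\tau\to\infty$. The factor $\delta_u$ multiplies the components in $\n^-$ by positive powers of $\lambda/\tau$. So the path has length $O(1/\tau)$.

Since $B_c$ is compact, for large $\tau$ this path has a horizontal lift through $[b_\tau,1]$, which stays within distance $O(1/\tau)$ of that point. As $b_\tau\in F$, Taylor's theorem gives $J^k=O(\tau^{-j})$ along the lift, for all $j$ and $k$.

Now apply $(e^{-\tau X},e^{-\tau(c+E)}g_\tau)$. This produces the horizontal lift of $\gamma_y$ through $z$, which does not depend on $\tau$. The norm of $e^{-\tau(c+E)}g_\tau$ grows at most polynomially, so every $J^k$ vanishes on this lift. The lift therefore lies over $F$, hence in $\YY$. The same argument applies to $-X$.
\end{Pf}

The closure of each nontrivial $e^{\RR E}$-orbit is thus a loop at $o$, and this loop lifts. If $\Lambda$ is a finite union of orbit closures, the lifted loops form a covering graph of $\Lambda$. Hence every Lipschitz path in $\Lambda$ lifts.

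\subsection{Flatness and completeness: proof of \ref{rigidity}}

\begin{proposition}\label{paths}
For $g\in\GG$ and $v\in\n^-$, the path $y(s)=ge^{sv}.o$, $s\in\RR$, lifts.
\end{proposition}

\begin{Pf}
It suffices to show that each $s_0$ has a left and a right closed neighborhood on which the path lifts. Translating $s$ and changing the sign of $v$, we need only treat an interval $[0,\epsilon]$. The path is polynomial and the Bruhat cells are semialgebraic. So we may choose $\epsilon$ such that $y((0,\epsilon])$ lies in one cell.

By lemma \ref{arcs}, the arcs $\gamma_s=\gamma_{y(s)}$, $0<s\le\epsilon$, form a smooth family ending at $o$. They lie on rational curves of bounded degree, so their lengths are bounded by Crofton's formula. With constant speed parametrizations, some sequence $\gamma_{s_k}$, $s_k\to0$, converges uniformly to a Lipschitz path $\gamma_0$ from $y(0)$ to $o$.

The set
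$$\Sigma=\{(s,e^{uE}y(s))\ |\ 0<s\le\epsilon,\ u\in\RR\}$$
is semialgebraic of dimension at most $2$. Its frontier has dimension at most $1$ \cite[2.8.13]{BCR}. So the fiber $\Lambda$ of its closure over $s=0$ is compact, semialgebraic, $e^{\RR E}$-invariant, and of dimension at most $1$. Such a set is a finite union of orbit closures. It contains $\gamma_0$, so $\gamma_0$ lifts.

Fix $z'\in\YY$ above $o$. For $s\in[0,\epsilon]$, let $z_s\in\YY$ be the initial point of the lift of $\gamma_s$ ending at $z'$. For $s>0$ these lifts sweep out a smooth surface $[\beta(s,u),g(s,u)]$, which we may take constant along $u=\infty$. Since $\beta$ lies in $F$, both $\beta^*\omega$ and $g^{-1}dg$ satisfy the Maurer--Cartan equation. They agree in the $u$-direction and along $u=\infty$, so they are equal. Thus $s\mapsto z_s$ is horizontal on $(0,\epsilon]$.

Horizontal lifts depend continuously on the path, for uniform convergence with bounded Lipschitz constants. (This follows from Arzel\`a--Ascoli and uniqueness of lifts.) So $z_{s_k}\to z_0$. By local existence and uniqueness near $z_0$, the curve $z_s$ is a horizontal lift on all of $[0,\epsilon]$. Finally, every point of $\YY$ above $y(s)$ is of the form $z_s$, as one sees by lifting $\gamma_s$ from that point.
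\end{Pf}

Apply the proposition at $[b_0,g_0]$. The lift is $[\beta(s),g_0e^{sv}]$, where $\beta$ is the integral curve of $\tilde v$ through $b_0$. Since $b_0\in F$ was arbitrary, the integral curves of $\tilde v$ through points of $F$ are complete and stay in $F$, for every $v\in\n^-$.

As $F$ is $P$-invariant and $\g=\n^-+\p$, it follows that $F$ is open. It is also closed, and it is nonempty by proposition \ref{flatpoint}. Since $M$ is connected, $F=B$, and the geometry is flat.

Now $v\mapsto\tilde v$ is a homomorphism, and $\tilde v$ is complete for $v\in\n^-\cup\p$. A finite-dimensional Lie algebra generated by complete vector fields consists of complete vector fields \cite{Pa}, so $\omega$ is complete. The developing map of a complete flat Cartan geometry is a covering \cite[ch.~5]{Sharpe}. Hence $M\cong\Gamma\backslash\widetilde\XX$. $\diamondsuit$

\end{document}
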